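\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cG}{{\mathcal G}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Stability of spinning solitons]{Minimization under constraint and the
stability of spinning solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass[2020]{35Q55; 35B35; 35J20}
\keywords{Constrained minimization, vortex solitons, cubic-quintic
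Schr\"odinger equation, spectral stability, orbital stability}

\begin{abstract}
We prove that the vortex solitons of degree one obtained by minimization
under a mass constraint are linearly stable when their mass is large. The
result holds in dimensions two and three, for the cubic-quintic
Schr\"odinger equation and a general class of competing nonlinearities,
with no symmetry imposed on the perturbations. We also prove nonlinear
orbital stability under perturbations with a discrete rotational symmetry,
and give an application to Klein-Gordon equations.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with standing waves which minimize the energy at fixed
mass within a class of symmetric functions, but are saddle points outside
that class. The mechanism which keeps them stable can be isolated in an
elementary statement. Let $S(t)$ be a group of bounded linear operators on
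a complex Hilbert space $X$, and let $\cQ$ be a bounded Hermitian form on
$X$.

\begin{proposition}\label{abstract}
Assume that
\begin{enumerate}
\item[(H0)] $\cQ$ is conserved by $S(t)$;
\item[(H1)] $\cQ$ is coercive on a closed hyperplane of $X$;
\item[(H2)] $\cQ$ takes both signs on a two-dimensional invariant subspace $\Pi$.
\end{enumerate}
Then $\Pi$ has a closed invariant complement on which $S(t)$ is bounded
uniformly in $t\in\R$.
\end{proposition}

\begin{proof}
The form $\cQ$ is nondegenerate on $\Pi$. Hence the $\cQ$-orthogonal $X'$
of $\Pi$ is a closed complement, and it is invariant by (H0). Fix
$Z_-\in\Pi$ with $\cQ[Z_-]<0$. It does not lie in the hyperplane of (H1).
So for any $Z\in X'$ there is $\lambda\in\C$ such that $Z+\lambda Z_-$
does, and
$$
\cQ[Z]\geq\cQ[Z+\lambda Z_-]\geq\gamma\|Z+\lambda Z_-\|_X^2\geq\gamma'\|Z\|_X^2,
$$
with $\gamma,\gamma'>0$, because the projection onto $X'$ is bounded. We
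conclude by (H0).
\end{proof}

We shall apply this to the equation
\begin{equation}\label{nls}
i\psi_t+\Delta\psi+f(\psi)=0\quad\text{in $\R\times\R^N$},\qquad N=2,3,
\end{equation}
the model case being $f(\psi)=|\psi|^2\psi-|\psi|^4\psi$. A {\em spinning
soliton}, or vortex soliton, of degree one is a finite energy solution
$e^{i\omega t}e^{i\theta}U(r,z)$, where $(r,\theta,z)$ are cylindrical
coordinates. The existence of such waves is well understood; see~\cite{IW}
for the plane. For $N\geq3$, Badiale and Rolando~\cite{BaRo} obtained $U$
as a minimizer at any large prescribed mass, and Jeanjean and
Squassina~\cite{JS} recovered this as an application of their added mass
technique.

A main reason for working at prescribed mass is that minimization usually
yields stability, by the argument of Cazenave and Lions~\cite{CL}. For a
vortex, however, that argument only controls perturbations of the form
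$e^{i\theta}w(r,z)$. The dangerous perturbations are the other ones, which
break the ring into fragments or expel its core. The energy criterion
of~\cite{GSS} does not give stability either, since a vortex is not a local
minimizer (Remark~\ref{saddle}). For pure powers in the plane,
Mizumachi~\cite{Miz} proved that vortices of large degree are in fact
unstable.

Numerical work has long indicated that competing nonlinearities behave
differently. Stable cubic-quintic vortices of large mass were observed in
the plane by Quiroga-Teixeiro and Michinel~\cite{QM} in 1997. Pego and
Warchall~\cite{PW} supported their spectral stability by Evans function
computations. Stable vortex tori of degree one were then found in $\R^3$ by
Mihalache et al.~\cite{Mih}, and later in models of quantum
droplets~\cite{Kar,Li}. Cuccagna and Maeda~\cite{CM} take spectral
stability as a hypothesis and study its consequences for the nonlinear
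flow. To our knowledge, no spinning soliton of an equation of the
form~\eqref{nls} has so far been proved to be spectrally stable.

We prove that, in both dimensions, {\em every} constrained minimizer of
degree one and large mass is linearly stable. Such a minimizer is a round
droplet of large radius $R$, pierced by a thin vortex line. We show that
the Hessian of the action is positive on all the angular modes $k\geq2$.
The negative directions belong to the mode $k=1$. There we add to the
Hessian a multiple of the angular momentum, of size $R^{-2}\log^2R$, and
apply Proposition~\ref{abstract}, with $\Pi$ generated by translations and
Galilean boosts. The main task is to check (H1). We use no expansion of the
profile, no uniqueness or nondegeneracy, and no numerical computation. What
we need to know about $U$ comes from comparing it with functions to which
mass has been added, or from which mass has been removed.

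Several tools are classical. The use of the translation mode as a positive
solution of a cooperative system comes from the theory of Ginzburg-Landau
vortices, see Mironescu~\cite{Mir}. Here that mode changes sign, and in
$\R^3$ it has to be combined with the rotation mode. The convergence to a
ball follows Modica~\cite{Mod}, the iteration in Lemma~\ref{core} follows
Caffarelli and C\'ordoba~\cite{CC}, and the reflection argument in
Section~\ref{pf1} is that of Lopes~\cite{Lop}.

Section~\ref{statements} contains the statements. They concern the
minimizers, linear stability, nonlinear stability and the Klein-Gordon
equation (subsections~\ref{st1}--\ref{st4}). The proofs are given in
Section~\ref{proofs}.

\vskip14pt
\begin{center}\textbf{Notations.}\end{center}
\begin{enumerate}
\item We write $x=(y,z)\in\R^2\times\R^{N-2}$ and
$y=(r\cos\theta,r\sin\theta)$. If $N=2$, whatever refers to $z$ is to be
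ignored. A function is {\em axial} if it depends only on $(r,z)$.
\item $B_t$ is the ball $\{|x|<t\}$ and $\cZ(t)$ is the cylinder
$\{r\leq t,\ |z|\leq t\}$.
\item Unless otherwise stated, integrals are over $\R^N$. The $L^2$ product
and norm are $\langle u,v\rangle=\int u\cdot\bar v$ and $\|u\|$. We set
$t_\pm=\max\{\pm t,0\}$.
\item A {\em test function} is a real axial Lipschitz function with compact
support in $\{r>0\}$.
\item The form of a Schr\"odinger operator $L$ is $L(u,v)$, and
$L[u]=L(u,u)$. The {\em localization formula} states that, if the $\chi_j$
are Lipschitz and $\sum\chi_j^2=1$, then
$L[u]=\sum L[\chi_ju]-\sum\int|\nabla\chi_j|^2|u|^2$.
\item $C$ and $\gamma$ denote positive constants which, unless otherwise
stated, depend only on $f$ and $N$. Limits and the symbol $o(\cdot)$ refer
to the mass tending to infinity, uniformly over all minimizers.
\end{enumerate}

\section{Statements of the main results}\label{statements}

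\subsection{The minimization problem}\label{st1}
Let $N\in\{2,3\}$ and $f(\psi)=f(|\psi|)\psi/|\psi|$, where $f$ is real on
$[0,\infty)$. Set $F(s)=\int_0^sf$. Throughout the paper we assume:
\begin{itemize}
\item[$(f_1)$] $f\in C^1([0,\infty))\cap C^2((0,\infty))$, $f(0)=f'(0)=0$,
and $f\leq0$ on $[s_1,\infty)$ for some $s_1>0$. Moreover
$|f'(s)|\leq C(1+s^\beta)$ for some $\beta>0$, with $\beta=4$ if $N=3$.
\item[$(f_2)$] There are $\omega_*,s_*>0$ such that
$W(s):=\frac{\omega_*}{2}s^2-F(s)$ satisfies
$$
W>0\ \text{ on }(0,s_*),\qquad W(s_*)=0<W''(s_*),\qquad W'>0\ \text{ on }(s_*,\infty).
$$
\end{itemize}

\begin{remark}
For $f(s)=s^3-s^5$ we have $\omega_*=\frac3{16}$ and
$W(s)=\frac16s^2(s^2-\frac34)^2$. The assumptions also hold for $s^q-s^p$
with $1<q<p$ (and $p\leq5$ if $N=3$), and for the quantum droplet
nonlinearities $s^3-s^4$ and $-s^3\log s^2$.
\end{remark}

Let $H_s$ be the space of axial $u\in H^1(\R^N;\C)$ with $u/r\in L^2$. As
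in~\cite{BaRo,JS}, consider
\begin{equation}\label{min}
m(c)=\inf\{J(u):\,u\in H_s,\ \|u\|^2=c\},\qquad
J(u)=\int\frac12|\nabla u|^2+\frac{|u|^2}{2r^2}-F(|u|).
\end{equation}
The following facts are essentially known, and we prove them for
completeness.

\begin{proposition}\label{exist}
For large $c$, every minimizing sequence for~\eqref{min} is relatively
compact in $H_s$ up to translations in $z$. Up to such a translation and a
constant phase, every minimizer is a function $U$ which is positive for
$r>0$, even in $z$ and nonincreasing in $|z|$. For some $\omega>0$, the
function $\Psi=e^{i\theta}U$ solves $-\Delta\Psi+\omega\Psi=f(\Psi)$.
\end{proposition}

From now on $U$ is any such minimizer.

\subsection{Linear stability}\label{st2}
Writing $\psi=e^{i\omega t}(\Psi+w)$ and linearizing~\eqref{nls}, we get
\begin{equation}\label{lin}
iw_t=\cH w,\qquad \cH w:=-\Delta w+\omega w-Df(\Psi)w.
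\end{equation}
This is a bounded real-linear perturbation of the free equation. It defines
a group on $L^2$ and on $H^2$, hence on $H^1$. For $k\geq0$, let $X_k$ be
the subspace of $H^1(\R^N;\C)$ consisting of the functions with angular
Fourier modes $1+k$ and $1-k$ only. These subspaces are invariant, and
$X_0=e^{i\theta}H_s$. Our main result is the following

\begin{theorem}\label{main}
There exists $c_0>0$ such that, for every $c\geq c_0$ and every minimizer
$U$, the spectrum of $-i\cH$ lies on the imaginary axis. More precisely,
there is $C_U>0$ with the following properties.
\begin{enumerate}
\item[i)] Every solution of~\eqref{lin} satisfies
$\|w(t)\|_{H^1}\leq C_U(1+|t|)^3\|w(0)\|_{H^1}$.
\item[ii)] If $w(0)\perp X_0$, then there is $v\in\R^2$ such that
$$
|v|+\sup_{t\in\R}\|w(t)-t\,v\cdot\nabla_y\Psi\|_{H^1}\leq C_U\|w(0)\|_{H^1}.
$$
\end{enumerate}
\end{theorem}

Thus the perturbations which break the symmetry stay bounded, apart from a
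uniform drift of the whole soliton. To state the estimates behind this, we
introduce on axial functions the operators
$$
L_+=-\Delta+\frac1{r^2}+\omega-f'(U),\qquad
L_-=-\Delta+\frac1{r^2}+\omega-\frac{f(U)}{U}.
$$
For $k\geq1$ we write $w\in X_k$ as
$w=e^{i\theta}\big(\re(Ae^{ik\theta})+i\re(iBe^{ik\theta})\big)$, where
$Z=(A,B)$ is a pair of complex axial functions. Let $\Sigma(A,B)=(B,A)$.
Multiplication of $w$ by $i$ acts on $Z$ as $-i\Sigma$, and~\eqref{lin}
becomes
$$
Z_t=i\Sigma H_kZ,\qquad
H_k=\begin{pmatrix}L_++k^2/r^2&-2k/r^2\\-2k/r^2&L_-+k^2/r^2\end{pmatrix}.
$$
Both $H_k[Z]$ and $\langle\Sigma Z,Z\rangle$ are conserved. Define $R$ and
$\Omega$ by
$$
c=s_*^2|B_R|,\qquad \Omega=450\,R^{-2}\log^2R.
$$

\begin{theorem}\label{coercive}
For large $c$ and every minimizer $U$ we have
\begin{enumerate}
\item[i)] $H_k[Z]\geq R^{-3}\|Z\|^2$ on $X_k$, for all $k\geq2$;
\item[ii)] $H_1[Z]+\Omega\langle\Sigma Z,Z\rangle\geq R^{-3}\|Z\|^2$ on a
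closed complex hyperplane of $X_1$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{saddle}
The function $\partial_{y_1}\Psi$ corresponds to $T=(U_r,U/r)$, so that
$H_1T=0$. Hence
$$
H_1[(|U_r|,U/r)]=-8\int(U_r)_-\,U\,r^{-3}<0.
$$
Since $X_1$ is tangent to the mass constraint, $\Psi$ is not a local
minimizer of the energy at fixed mass in $H^1(\R^N;\C)$.
\end{remark}

\subsection{Nonlinear stability}\label{st3}
For an integer $n\geq2$, let $H^1_n$ be the space of $\psi\in H^1(\R^N;\C)$
with $\psi(r,\theta+2\pi/n,z)=e^{2\pi i/n}\psi(r,\theta,z)$. For instance
$H^1_2$ consists of all the functions which are odd in $y$. It contains the
mode $k=2$, which tends to split the ring in two. Let $\cG_c$ be the set of
the functions $e^{i\theta}u$, where $u$ is a minimizer of~\eqref{min}.

\begin{theorem}\label{nonlinear}
Let $c\geq c_0$ and $n\geq2$. For every $\eps>0$ there is $\delta>0$ such
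that any solution $\psi\in C([0,t_*);H^1_n)$ of~\eqref{nls} which conserves
mass and energy satisfies
$$
\dist_{H^1}(\psi(0),\cG_c)<\delta\quad\Longrightarrow\quad
\dist_{H^1}(\psi(t),\cG_c)<\eps\quad\text{for all $t\in[0,t_*)$}.
$$
\end{theorem}

For the cubic-quintic equation every datum in $H^1_n$ generates such a
solution with $t_*=\infty$; see~\cite{Caz} for $N=2$ and~\cite{Zha} for
$N=3$.

\subsection{The Klein-Gordon equation}\label{st4}
Problem~\eqref{min} was studied in~\cite{BaRo} in order to construct
spinning solutions of $\psi_{tt}-\Delta\psi+\kappa^2\psi=f(\psi)$. If
$\kappa^2>\omega_*$ and $\nu=\sqrt{\kappa^2-\omega}$, then $e^{i\nu t}\Psi$
is such a solution. The linearized equation is
\begin{equation}\label{kg}
w_{tt}+2i\nu w_t+\cH w=0.
\end{equation}

\begin{proposition}\label{KG}
Fix $\kappa^2>\omega_*$ and let $c$ be large. If $w$ is a finite energy
solution of~\eqref{kg} with data orthogonal to $X_0$, then, for some
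$v\in\R^2$, the pair $(w-t\,v\cdot\nabla_y\Psi,\,w_t)$ is bounded in
$H^1\times L^2$ uniformly in time.
\end{proposition}

\begin{remark}
Our results are limited to degree one, and $c_0$ is not explicit. We do not
prove that $U$ is unique, so Theorem~\ref{nonlinear} concerns the set
$\cG_c$. We do not claim nonlinear stability in the whole of $H^1$. In view
of Remark~\ref{saddle} and~\cite{CM}, one expects it to fail through a slow
radiative drift of the core.
\end{remark}

\section{Proofs of the main results}\label{proofs}

Throughout this section $c$ is large.

\subsection{Proof of Proposition~\ref{exist}}\label{pf1}
Set
$$
e(u)=\frac12|\nabla u|^2+\frac{|u|^2}{2r^2}+W(|u|)\geq0,\qquad
\cE(u)=\int e(u)=J(u)+\frac{\omega_*}2\|u\|^2,
$$
and $\cE_c=m(c)+\omega_*c/2$. We have
$\cE(v(\cdot/t))\leq\max\{1,t^N\}\cE(v)$, strictly if $t>1$ and $v\neq0$.
Taking $t^N=c/\|v\|^2$, as in~\cite{JS}, we obtain
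\begin{equation}\label{added}
\cE(v)\geq\min\{1,\|v\|^2/c\}\,\cE_c\qquad\text{for all $v\in H_s$},
\end{equation}
with strict inequality if $0<\|v\|^2<c$. Let
$\Gamma(s)=\int_0^s\sqrt{2W}$ and $\sigma=\Gamma(s_*)$. Let $q$ solve
$q'=-\sqrt{2W(q)}$, $q(0)=s_*/2$; it tends exponentially to $s_*$ at
$-\infty$ and to $0$ at $+\infty$. Inserting
$v=\min\{r,1\}\,q(|x|-R-C)$ in~\eqref{added}, we find
\begin{equation}\label{upper}
\cE_c\leq(\sigma+o(1))|\partial B_R|.
\end{equation}
In particular $\cE_c/c\leq C/R$ and $m(c)<0$.

\vskip4pt\noindent{\bf Step I. [Compactness]}
A minimizing sequence $(u_j)$ is bounded in $H_s$. It has no subsequence
tending to $0$ in $L^3$, since $F(s)\leq\eps s^2+C_\eps s^3$ and $m(c)<0$.
By~\cite[Lemma I.1]{Lio} some unit balls carry a mass bounded from below,
and by axial symmetry they stay at bounded distance from the axis. So,
after translations in $z$ and along a subsequence,
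$u_j\rightharpoonup u\neq0$. The Brezis-Lieb lemma gives
$\cE_c=\cE(u)+\lim\cE(u_j-u)$ and $c=\|u\|^2+\lim\|u_j-u\|^2$.
By~\eqref{added} this forces $\|u\|^2=c$. Then $\cE(u_j-u)\to0$, and
$u_j\to u$ in $H_s$.

\vskip4pt\noindent{\bf Step II. [A priori bounds]}
If $u$ is a minimizer, so is $U=|u|$. For $v=\min\{U,s_1\}$ we have
$J(v)\leq m(c)$, while~\eqref{added} gives $J(v)\geq m(c)\|v\|^2/c$. Thus
$\|v\|^2=c$ and $U\leq s_1$. The function $\Psi=e^{i\theta}U$ solves
$-\Delta\Psi+\omega\Psi=f(\Psi)$ for some $\omega\in\R$. The Pohozaev
identity reads
$(\omega_*-\omega)c=\frac{N-2}{N}\|\nabla\Psi\|^2+2\int W(U)$. Moreover
$W'(U)\leq(\omega_*-\omega)U$ at a maximum point of $U$. Therefore
\begin{equation}\label{omega}
0<\omega_*-\omega\leq C/R,\qquad \max U\leq s_*+o(1).
\end{equation}
By elliptic regularity $\|\Psi\|_{C^2}\leq C$, so that $e(U)\leq C$, and
$U$ is of class $C^3$ where it is positive. Since $\omega>0$, $\Psi$ decays
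exponentially together with its first two derivatives.

Regard $\tilde U=U/r$ as a function on $\R^4\times\R^{N-2}$. It is bounded
and solves $\Delta\tilde U=(\omega-f(U)/U)\tilde U$ off the axis, hence
everywhere. The Harnack inequality and the gradient estimate give
$\tilde U>0$ and $|\nabla\tilde U|\leq C\tilde U$. So there is $r_*>0$,
independent of $c$, such that
\begin{equation}\label{harnack}
|\nabla U|\leq CU\quad\text{for $r\geq r_*/2$},\qquad
U_r>0\quad\text{for $r\leq r_*$}.
\end{equation}
We take $r_*\leq1$. As $U>0$ for $r>0$ and $|\nabla u|=|\nabla U|$, the
phase of $u$ is constant. Minimality and the equation $L_-U=0$ yield
\begin{equation}\label{second}
L_+[A]\geq0\quad\text{if $A\in H_s$, $A\perp U$},\qquad
L_-[U\phi]=\int U^2|\nabla\phi|^2\geq0.
\end{equation}

\vskip4pt\noindent{\bf Step III. [Symmetry, $N=3$]}
Translate $U$ so that the plane $z=0$ bisects the mass. The even
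reflections of the two halves are both minimizers, hence solutions. By
unique continuation $U$ is even. By~\eqref{second}, $L_+\geq0$ on the
functions which are odd in $z$. Since $L_+U_z=0$, the form of $L_+$
vanishes at the odd function $\operatorname{sign}(z)|U_z|$, which is thus
in the kernel of $L_+$. By the strong maximum principle $U_z\neq0$ for
$r,z>0$. Hence $U_z<0$ there.\qed

\subsection{The shape of the minimizers}
We shall use that $W(s)$ is comparable to $s^2(s-s_*)^2$ on $[0,s_1]$. We
fix three scales
$$
R_0=R/\log^2R,\qquad R_1=R/\log R,\qquad R_2=R\log^2R.
$$

\begin{lemma}\label{ball}
We have $U(R\,\cdot)\to s_*\mathbf 1_{B_1}$ in $L^2(\R^N)$, and
$\int_{\{R/2<r<2R\}}U_r^2\geq\gamma R^{N-1}$.
\end{lemma}

\begin{proof}
Let $E_t=\{U>t\}$. For $t$ in a compact subset of $(0,s_*)$, the function
$|U-s_*\mathbf 1_{E_t}|^2$ is bounded by a constant times $W(U)$.
By~\eqref{upper} its integral is $o(R^N)$. Thus $|E_t|=(1+o(1))|B_R|$, and
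the perimeter satisfies $P(E_t)\geq(1-o(1))|\partial B_R|$. The coarea
formula gives $\int_0^{s_*}\sqrt{2W(t)}P(E_t)\,dt\leq\cE_c$.
By~\eqref{upper} there is $t\in[s_*/3,2s_*/3]$ with
$P(E_t)\leq(1+o(1))|\partial B_R|$. A set whose isoperimetric deficit tends
to zero is close in relative measure to a ball~\cite{FMP}. Since
$E_t=-E_t$, the ball can be centered at the origin. This proves the first
assertion.

It follows that $\Gamma(U(R\,\cdot))\to\sigma\mathbf 1_{B_1}$ in
$L^1_{\rm loc}$. By lower semicontinuity,
$$
\gamma R^{N-1}\leq\int_{\{R/2<r<2R\}}|\partial_r\Gamma(U)|
\leq(2\cE_c)^{1/2}\Big(\int_{\{R/2<r<2R\}}U_r^2\Big)^{1/2},
$$
and the second assertion follows from~\eqref{upper}.
\end{proof}

Fix $\delta\in(0,s_*/3)$ such that $W''\geq W''(s_*)/2$ on
$[s_*-\delta,s_*+\delta]$. By adding mass we now show that the core of the
vortex is thin.

\begin{lemma}\label{core}
There is $\rho=C\log R$ such that $U\geq s_*-\delta$ in
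$\cZ(R/5)\cap\{r\geq\rho\}$.
\end{lemma}

\begin{proof}
Let
$$
I(t)=\int_{B_t\cap\{U<s_*\}}e(U),\qquad Y(t)=I(t)+\int_{B_t}(s_*-U)_+^2 .
$$
Take $R/2\leq t\leq R-1$, $\chi=\min\{1,(t+1-|x|)_+\}$ and
$v_0=s_*\min\{r,1\}$. The function $v=U+\chi(v_0-U)_+$ has mass at least
$c$, so $\cE(v)\geq\cE(U)$ by~\eqref{added}. It differs from $U$ only in
$B_{t+1}\cap\{U<v_0\}$. On this set we have $v=v_0$ inside $B_t$, and
$e(v)\leq C\big(e(U)+(s_*-U)^2+e(v_0)\big)$ outside $B_t$. Moreover
$\int_{B_R}e(v_0)\leq CR^{N-2}\log R$, and the region $\{r<1\}$ contributes
at most $CR^{N-2}$ to $I(t)$. Hence
\begin{equation}\label{fill}
I(t)\leq C\big(Y(t+1)-Y(t)\big)+C_0R^{N-2}\log R.
\end{equation}
By Lemma~\ref{ball}, the sets $\{U<\tau\}$ with $s_*/3<\tau<2s_*/3$ fill
less than half of $B_t$. The relative isoperimetric inequality and the
coarea formula give $|B_t\cap\{U<s_*/3\}|\leq CI(t)^{N/(N-1)}$. Thus
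$Y\leq CI+CI^{N/(N-1)}$.

Suppose that $I(R/2)\geq2C_0R^{N-2}\log R$. Then $I(t)\geq1$,
and~\eqref{fill} gives $Y(t+1)\geq Y(t)+\gamma Y(t)^{1-1/N}$. So $Y^{1/N}$
increases by a fixed amount at each step, and $Y(R)\geq\gamma R^N$. This
contradicts Lemma~\ref{ball} and~\eqref{upper}. Therefore
$I(R/2)\leq CR^{N-2}\log R$.

By this bound and Lemma~\ref{ball}, we can find $r_1,z_1\in[R/5,R/4]$ with
$$
U(r_1,z_1)>s_*-\delta/2,\qquad
\int_0^{R/4}\big(e(U)\mathbf 1_{\{U<s_*\}}\big)(r,z_1)\,r\,dr\leq C\log R.
$$
If $U(r_0,z_1)<s_*-\delta$ for some $r_0\leq R/5$, the last integral is at
least $r_0\big(\Gamma(s_*-\delta/2)-\Gamma(s_*-\delta)\big)$. So
$r_0\leq C\log R$. We conclude by the monotonicity of $U$ in $|z|$.
\end{proof}

By removing mass we obtain a trace inequality on the boundary layer of the
droplet.

\begin{lemma}\label{trace}
If $p\geq0$ is axial, bounded, Lipschitz and vanishes for $r\leq4$, then
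\begin{equation}\label{tr}
\int e(U)\,p\leq C\int U^2|\nabla p|+\frac CR\int U^2p.
\end{equation}
Moreover $\sup_{\{r\geq R_2\}}U\to0$.
\end{lemma}

\begin{proof}
By truncation we may assume that $p$ has compact support. Tile the $(r,z)$
half-plane by unit squares $q$ (unit intervals if $N=2$). Write $q\sim q'$
if $q$ and $q'$ touch, and let $q^*$ be the union of the cells touching
$q$. Let $\mu_q$ and $e_q$ be the integrals of $U^2$ and $e(U)$ over the
solid of revolution generated by $q$. For cells in $\{r\geq3\}$,
by~\eqref{harnack}, both $r$ and $U$ vary by a bounded factor on $q^*$, and
$e(U)\leq CU^2$ there.

Let $S$ be a finite family of cells in $\{r\geq4\}$ and set
$v=U\min\{1,\dist(\cdot,S)\}$. Then $v=0$ on $S$, $e(v)\leq CU^2$ on the
neighbouring cells, and $v=U$ elsewhere. By~\eqref{added} we have
$\cE(U)-\cE(v)\leq CR^{-1}(c-\|v\|^2)$. Hence
$$
\sum_{q\in S}e_q\leq C\sum_{q\in S,\ q'\notin S,\ q\sim q'}\mu_q+\frac CR\sum_{q\in S}\mu_q.
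$$
Let $p_q$ be the mean of $p$ on $q$. Taking $S=\{q:p_q>t\}$ and integrating
in $t>0$, we get
$$
\sum_qe_qp_q\leq C\sum_{q\sim q'}\mu_q|p_q-p_{q'}|+\frac CR\sum_q\mu_qp_q.
$$
The Poincar\'e inequality gives
$|p_q-p_{q'}|+\int_q|p-p_q|\,drdz\leq C\int_{q^*}|\nabla p|\,drdz$,
and~\eqref{tr} follows.

Now let $p=p(r)$ vanish for $r\leq KR$, where $K\geq1$. Let $\xi$ be a
Lipschitz cutoff with $\xi(s)=0$ for $s\leq s_*/3$ and $\xi(s)=1$ for
$s\geq2s_*/3$. Then $U^2\leq Ce(U)+C\xi(U)$ and $|\nabla\xi(U)|\leq Ce(U)$.
The support of $h=\xi(U)p$ has $drdz$-measure at most $CR^{N-1}/K$. Apply
the $L^1$ Sobolev inequality in dimension $N-1$ to $rh$, and use
$\int h\,dr\leq\int r|h_r|\,dr$. We obtain
$\int h\leq CRK^{-1/2}\int|\nabla h|$. Together with~\eqref{tr}, this gives
$$
\int U^2p\leq C(1+RK^{-1/2})\Big(\int U^2|p'|+\frac1R\int U^2p\Big).
$$
Fix $K$ so large that the last term can be absorbed. Then
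$M(t)=\int_{\{r>t\}}U^2$ satisfies $M\leq-CRM'$ for $t>KR$. Hence
$M(R_2)\leq c\,e^{-\gamma\log^2R}\to0$. As $|\nabla U|\leq C$, the proof is
complete.
\end{proof}

Set $M_\pm=L_\pm+r^{-2}$ and $\Theta=zU_r-rU_z$. Differentiating the
equation of $U$, we find
\begin{equation}\label{modes}
M_+U_r=\frac{2U}{r^3},\qquad M_-\frac Ur=\frac{2U_r}{r^2},\qquad
M_+\Theta=\frac{2zU}{r^3},\qquad M_-\frac{zU}r=\frac{2\Theta}{r^2}.
\end{equation}
In other words $H_1$ annihilates the translation mode $(U_r,U/r)$ and the
rotation mode $(\Theta,zU/r)$. The next lemma shows that near each point of
the axis one of them has a sign.

\begin{lemma}\label{sign}
We have $U_r>0$ in $\cZ(R/8)$. If $N=3$, we have $\Theta>0$ for $r,z>0$.
\end{lemma}

\begin{proof}
In $\{z\geq0\}$ the function $\Theta_-$ vanishes for $z=0$ and,
by~\eqref{harnack}, for $r\leq r_*$. Let $A\in H_s$ be its odd extension.
By~\eqref{modes} we have $M_+[A]\leq0$, while $L_+[A]\geq0$
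by~\eqref{second}. So $A=0$, and $\Theta>0$ by the strong maximum
principle.

We next claim that
\begin{equation}\label{gap}
M_+[A]\geq\gamma\rho^{-2}\|A\|^2\quad\text{for test functions $A$ supported in $\cZ(R/5)$}.
\end{equation}
Apply~\eqref{second} to $A-c^{-1}\langle A,U\rangle U$. Since
$|L_+U|\leq CU$, we get $L_+[A]\geq-Cc^{-1}\|A\|_{L^1}^2$. This is at least
$-CR^{-1}\|A\|^2$ if $A$ also vanishes for $r\geq2\sqrt R$. On the other
hand, by Lemma~\ref{core} and~\eqref{omega}, the potential of $L_+$ is at
least $\gamma$ in $\cZ(R/5)\cap\{r\geq\rho\}$. Localizing at the scale
$\sqrt R$, we obtain on $\cZ(R/5)$ the two form inequalities
$$
M_+\geq r^{-2}-CR^{-1},\qquad M_+\geq\gamma-C\mathbf 1_{\{r\leq\rho\}}.
$$
A convex combination, in which the weight of the second is a small multiple
of $\rho^{-2}$, proves~\eqref{gap}.

Let $v=(U_r)_-$, which vanishes near the axis. For an axial cutoff $\eta$
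supported in $\cZ(R/5)$, we test the first equation in~\eqref{modes} with
$\eta^2v$ and get $M_+[\eta v]\leq\int|\nabla\eta|^2v^2$. By~\eqref{gap},
$$
\|v\|_{L^2(\cZ(t))}\leq\tfrac12\|v\|_{L^2(\cZ(t+C\rho))}\qquad\text{whenever $t+C\rho\leq R/5$}.
$$
Iterating about $R/\log R$ times, and recalling that $v$ is uniformly
Lipschitz, we obtain $v\leq e^{-\sqrt R}$ in $\cZ(R/7)$. Also, by
Lemma~\ref{core} and~\eqref{harnack}, $U\geq R^{-C}$ in
$\cZ(R/7)\cap\{r\geq r_*/2\}$.

Suppose that $U_r(x_0)\leq0$ at some $x_0\in\cZ(R/8)$. Then $r(x_0)>r_*$.
The function $U_r+8r_*^{-2}e^{-\sqrt R}|x-x_0|^2$ is positive on the sphere
$|x-x_0|=r_*/2$, so it has a nonpositive minimum inside. At the minimum
point $|U_r|\leq e^{-\sqrt R}$ and $-\Delta U_r\leq Ce^{-\sqrt R}$.
Then~\eqref{modes} gives $R^{-C}\leq Ce^{-\sqrt R}$, which is false for
large $R$.
\end{proof}

\subsection{Proof of Theorem~\ref{coercive}}
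The forms have real coefficients, and the axis has zero $H^1$ capacity. So
it suffices to consider pairs $Z=(A,B)$ of test functions. Note that
\begin{equation}\label{order}
H_{k+1}[Z]-H_k[Z]=\int\frac{(2k+1)|Z|^2-4AB}{r^2}\geq\int\frac{|Z|^2}{r^2},\qquad k\geq1.
\end{equation}
We begin with an estimate near the axis and an estimate away from it.

\begin{lemma}\label{inner}
If $Z$ is supported in $\{r\leq R_1\}$, then $H_1[Z]\geq-CR^{-2}\|Z\|^2$.
\end{lemma}

\begin{proof}
Suppose that $H_1(P_1,P_2)=0$ with $P_1,P_2>0$ near the support of $Z$.
Writing $Z=(P_1\eta,P_2\zeta)$ and integrating by parts, we get
$$
H_1[Z]=\int P_1^2|\nabla\eta|^2+P_2^2|\nabla\zeta|^2+\frac{2P_1P_2}{r^2}(\eta-\zeta)^2\geq0.
$$
By Lemma~\ref{sign} we may use $(U_r,U/r)$ where $|z|<R/8$, and
$\pm(\Theta,zU/r)$ where $\pm z>0$. The localization formula in the
variable $z$, at the scale $R$, concludes the proof.
\end{proof}

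\begin{lemma}\label{outer}
If $A$ is supported in $\{r\geq R_0\}$, then $L_+[A]\geq-2\int A^2/r^2$.
\end{lemma}

\begin{proof}
Let $\chi=\min\{r/R_0,1\}$ and $Y=\chi U_r\in H_s$. By~\eqref{modes},
$L_+U_r=-U_r/r^2+2U/r^3$. Therefore
$$
L_+[Y]=\int\Big(\chi'^2-\frac{\chi^2}{r^2}\Big)U_r^2+\frac{2\chi^2UU_r}{r^3}
=-\int_{\{r>R_0\}}\frac{U_r^2}{r^2}+2\int_{\{r>R_0\}}\frac{U^2}{r^4},
$$
where we integrated by parts in $r$. By Lemma~\ref{ball},
$$
\alpha^2:=\int_{\{r>R_0\}}\frac{U_r^2}{r^2}\geq\gamma R^{N-3},\qquad
\int_{\{r>R_0\}}\frac{U^2}{r^4}\leq\frac c{R_0^4}=o(\alpha^2).
$$
So $L_+[Y]=-(1-o(1))\alpha^2$. Since $\chi=1$ on the support of $A$, we
also have $|L_+(A,Y)|\leq(1+o(1))\alpha\|A/r\|$. By~\eqref{second}, $L_+$
is not negative definite on any plane. Hence it is nonnegative on the
$L_+$-orthogonal of $Y$, which means that
$$
L_+[A]\geq\frac{L_+(A,Y)^2}{L_+[Y]}\geq-(1+o(1))\|A/r\|^2.\qedhere
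$$
\end{proof}

The next lemma says that, away from the axis, the two components of a state
of low energy are almost orthogonal. The reason is that $A$ lives on the
boundary layer, whereas $B$ spreads over the whole droplet. We call a
function $h=h(r)$ {\em admissible} if $0\leq h\leq1$, $|h'|\leq C/R_0$ and
$h=0$ for $r\leq2R_0$.

\begin{lemma}\label{low}
Let $\|Z\|=1$ and $H_1[Z]\leq R_0^{-2}$. Then, for any admissible $h$,
$$
\int_{\{r<1/R\}}|Z|^2+\int_{\{r>2R_2\}}|Z|^2\leq\frac CR,\qquad
\Big|\int hAB\Big|\leq CR_0^{-1/2}.
$$
\end{lemma}

\begin{proof}
The singular terms of $H_1[Z]$ add up to $2\int(A-B)^2/r^2\geq0$, so
$\|\nabla Z\|\leq C$. The embedding $H^1(\R^2)\subset L^4(\R^2)$ in the
variable $y$ then gives the bound on $\{r<1/R\}$.

Localizing between $R_0$ and $2R_0$, and using Lemmas~\ref{inner}
and~\ref{outer} and $L_-\geq0$, we see that $H_1\geq-CR_0^{-2}$. Let
$0\leq\eta(r)\leq1$ be supported in $\{r\geq R_0\}$, with
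$|\eta'|\leq C/R_0$. The localization formula for $\eta/2$ and
$(1-\eta^2/4)^{1/2}$ now gives $H_1[\eta Z]\leq CR_0^{-2}$. Using again
Lemma~\ref{outer} and $L_-\geq0$, we deduce
\begin{equation}\label{both}
L_+[\eta A]\leq CR_0^{-2},\qquad L_-[\eta B]\leq CR_0^{-2}.
\end{equation}
By Lemma~\ref{trace} the potentials of $L_\pm$ exceed $\omega_*/2$ for
$r\geq R_2$. So~\eqref{both} gives the bound on $\{r>2R_2\}$.

Now choose $\eta$ equal to $1$ for $r\geq2R_0$, and set $A_1=hA$ and
$B_1=\eta B=U\phi$. Both are bounded in $H^1$. By~\eqref{second}
and~\eqref{both}, $\|U\nabla\phi\|\leq C/R_0$. Then~\eqref{tr} with
$p=\phi^2$ gives
\begin{equation}\label{layer}
\int W(U)\phi^2\leq C/R_0.
\end{equation}
The forms $L_++2r^{-2}$ and $L_-$ are nonnegative on the functions
supported in $\{r\geq R_0\}$. The Cauchy-Schwarz inequality
and~\eqref{both} yield $|L_\pm(A_1,B_1)|\leq C/R_0$. But $L_+-L_-$ is the
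multiplication by $d(U)$, where $d(s)=f(s)/s-f'(s)$. We have
$d(s_*)=W''(s_*)>0$ and $|d(s)-d(s_*)|^2s^2\leq CW(s)$ on $[0,s_1]$. Hence,
by~\eqref{layer},
$$
d(s_*)\Big|\int hAB\Big|\leq\Big|\int d(U)A_1B_1\Big|+\|(d(U)-d(s_*))B_1\|
\leq CR_0^{-1/2}.\qedhere
$$
\end{proof}

We can now prove Theorem~\ref{coercive}.

\vskip4pt\noindent{\bf Step I. [The modes $k\geq2$]}
By~\eqref{order} it suffices to treat $k=2$. Assume by contradiction that
$\|Z\|=1$ and $H_2[Z]<R^{-3}$. Then Lemma~\ref{low} applies,
by~\eqref{order}. Let $\chi_1=\cos\varphi$ and $\chi_2=\sin\varphi$, where
$\varphi(r)=0$ for $r\leq e^{-\pi}R_1$, $\varphi(r)=\pi/2$ for $r\geq R_1$,
and $r\varphi'=1/2$ in between. By~\eqref{order} and Lemmas~\ref{inner}
and~\ref{outer},
$$
H_2[\chi_1Z]\geq\int\Big(\frac1{r^2}-\frac C{R^2}\Big)\chi_1^2|Z|^2,\qquad
H_2[\chi_2Z]\geq\int\frac{\chi_2^2}{r^2}\big(2|Z|^2-8AB\big).
$$
The function $R_0^2\chi_2^2/r^2$ is admissible. Since $R_1=o(R)$, the
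localization formula and Lemma~\ref{low} give
$$
H_2[Z]\geq\frac12\int\frac{|Z|^2}{r^2}-CR_0^{-5/2}\geq\gamma R_2^{-2}-CR_0^{-5/2}>R^{-3},
$$
a contradiction.

\vskip4pt\noindent{\bf Step II. [The mode $k=1$]}
Here the cutoff has to extend down to the axis. With $\eps=1/\log R$, set
$$
\tau(r)=\min\Big\{1,\ \frac r{R_1}\Big(\frac{R_1}{\max\{r,1/R\}}\Big)^{\eps}\Big\},
\qquad\varphi=2\arctan\tau,
$$
and again $\chi_1=\cos\varphi$, $\chi_2=\sin\varphi=2\tau/(1+\tau^2)$. For
$r\geq R_1$ we have $\chi_1=0$. For $r\leq R_1$ we have
$r/R_1\leq\tau\leq e^2r/R_1$, and so
\begin{equation}\label{chi}
r/R_1\leq\chi_2\leq15\,r/R_1.
\end{equation}
Since $\varphi'=\chi_2\tau'/\tau$, the function $V=\chi_2^2/r^2-\varphi'^2$
satisfies
\begin{equation}\label{margin}
V=0\ \text{ for }r<\frac1R,\qquad
V\geq\frac\eps{R_1^2}=\frac{\log R}{R^2}\ \text{ for }\frac1R<r<R_1,\qquad
V=\frac1{r^2}\ \text{ for }r>R_1.
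\end{equation}
We prove ii) on the hyperplane $\int\chi_2AU=0$. Assume by contradiction
that $Z$ lies in it, that $\|Z\|=1$, and that
$$
\cQ[Z]:=H_1[Z]+\Omega\langle\Sigma Z,Z\rangle<R^{-3}.
$$
Then $H_1[Z]\leq\Omega+R^{-3}\leq R_0^{-2}$, and Lemma~\ref{low} applies.
With $g=2/r^2-\Omega$ we have
$$
\cQ[Z]=M_+[A]+M_-[B]-2\int g_+AB+2\int g_-AB.
$$
By~\eqref{second}, $L_+[\chi_2A]\geq0$ and $L_-[\chi_2B]\geq0$. So the
localization formula gives
$$
M_+[A]+M_-[B]\geq M_+[\chi_1A]+M_-[\chi_1B]+\int V|Z|^2.
$$
As $\Omega=2\cdot15^2R_1^{-2}$, it follows from~\eqref{chi} that
$g_+\leq2\chi_1^2/r^2$. This is where the angular momentum is used. By
Lemma~\ref{inner},
$$
M_+[\chi_1A]+M_-[\chi_1B]-2\int g_+AB\geq H_1[(\chi_1|A|,\chi_1|B|)]
\geq-\frac C{R^2}\int_{\{r<R_1\}}|Z|^2.
$$
Finally $g_-/\Omega=(1-(R_1/15r)^2)_+$ is admissible. Collecting these
estimates, and using~\eqref{margin} and Lemma~\ref{low}, we obtain
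$$
\cQ[Z]\geq\frac1{4R_2^2}\int_{\{1/R<r<2R_2\}}|Z|^2-CR^{-3}-C\Omega R_0^{-1/2}>R^{-3}.
$$
This contradiction completes the proof.\qed

\subsection{Proof of Theorem~\ref{main} and Proposition~\ref{KG}}
From now on the constants may depend on $U$. Since
$\re\langle\cH w,w\rangle\geq\|\nabla w\|^2-C\|w\|^2$, both inequalities of
Theorem~\ref{coercive} imply coercivity in the $H^1$ norm.

\vskip4pt\noindent{\bf Step I. [The modes $k\geq1$]}
On $\bigoplus_{k\geq2}X_k$ the conserved form $\re\langle\cH w,w\rangle$ is
coercive, so the flow is bounded. On $X_1$ the form $\cQ$ satisfies (H0)
and (H1). Let $T=(U_r,U/r)$ and $G=(0,rU)$. Then $H_1T=0$ and
$H_1G=-2\Sigma T$, so $T$ and $G-2itT$ are solutions. The plane $\Pi$
spanned by $T$ and $G$ is thus invariant. Moreover
$$
\cQ[T]=2\Omega\int\frac{UU_r}r=0,\qquad
\cQ(T,G)=\Omega\int rUU_r=-\Omega c\neq0,
$$
which gives (H2). The complex multiples of $T$ correspond to the functions
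$v\cdot\nabla_y\Psi$. So ii) follows from Proposition~\ref{abstract}.

\vskip4pt\noindent{\bf Step II. [The mode $k=0$]}
Let $w=e^{i\theta}(a+ib)$, with $a,b$ real and axial and
$\|w(0)\|_{H^1}=1$. Then $a_t=L_-b$ and $b_t=-L_+a$. The quantities
$\langle a,U\rangle$ and $L_+[a]+L_-[b]$ are conserved. By~\eqref{second},
$L_+[a]\geq-C(1+\|a\|)$ and $L_-[b]\geq0$. Hence
$$
L_+[a]\leq C,\qquad L_-[b]\leq C(1+\|a\|).
$$
Let $\|\cdot\|_*$ be the norm of the dual of $H_s$. By interpolation,
$\|u\|_{H_s}^2\leq2L_\pm[u]+C\|u\|_*^2$. So
$\|a\|_{H_s}\leq C(1+\|a\|_*)$, and
$$
\|a_t\|_*\leq CL_-[b]^{1/2}\leq C(1+\|a\|_*)^{1/2},\qquad\|b_t\|_*\leq C\|a\|_{H_s}.
$$
It follows that $\|a\|_{H_s}\leq C(1+|t|)^2$ and
$\|b\|_{H_s}\leq C(1+|t|)^3$. Together with ii), this proves i).

A group of polynomial growth has a generator with imaginary spectrum. The
conclusion is the same in $L^2$. Indeed $Df(\Psi)$ vanishes at infinity, so
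any spectrum off the imaginary axis would consist of eigenvalues with
eigenfunctions in $H^2$. Theorem~\ref{main} is proved.

\vskip4pt\noindent{\bf Step III. [The Klein-Gordon equation]}
On the mode $k$, equation~\eqref{kg} reads
$Z_{tt}-2i\nu\Sigma Z_t+H_kZ=0$. For $k\geq2$ the conserved energy
$\|Z_t\|^2+H_k[Z]$ is coercive, uniformly in $k$. For $k=1$ we use the
conserved form
$$
\tilde\cQ[(Z,Z_t)]=\|Z_t\|^2+\cQ[Z]-\frac\Omega\nu\im\langle Z_t,Z\rangle
\geq\frac12\|Z_t\|^2+\cQ[Z]-\frac{\Omega^2}{2\nu^2}\|Z\|^2.
$$
Since $\Omega^2=o(R^{-3})$ and $\nu^2>\kappa^2-\omega_*$, it satisfies
(H1). The solutions $T$ and $tT-i\nu G$ span an invariant plane. The first
is a null vector of $\tilde\cQ$, and its $\tilde\cQ$-product with the
second has modulus $\Omega(\nu c+\|T\|^2/2\nu)\neq0$. So (H2) holds, and
Proposition~\ref{abstract} yields Proposition~\ref{KG}.\qed

\subsection{Proof of Theorem~\ref{nonlinear}}
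By $(f_1)$ the energy $E(\psi)=\int\frac12|\nabla\psi|^2-F(|\psi|)$ is of
class $C^2$ on $H^1$. Let $\psi\in H^1_n$ have mass $c$. Write
$\psi=\psi_0+w$, with $\psi_0\in X_0$ and $w\in\bigoplus_{j\geq1}X_{jn}$,
and set $\tilde\psi_0=\sqrt c\,\psi_0/\|\psi_0\|$. We claim that there are
$\eps_0,\gamma>0$ such that
\begin{equation}\label{local}
E(\psi)\geq E(\tilde\psi_0)+\gamma\|w\|_{H^1}^2\qquad
\text{if $\dist_{H^1}(\psi,\cG_c)\leq\eps_0$}.
\end{equation}
The set $\cG_c$ is compact modulo translations. So it suffices to
prove~\eqref{local} near a given $\Psi=e^{i\theta}U$. Let
$S=E+\frac\omega2\|\cdot\|^2$. By rotational invariance $S'(\psi_0)w=0$. By
Theorem~\ref{coercive}\,i) and the continuity of $S''$, we get
$S(\psi)\geq S(\psi_0)+2\gamma\|w\|_{H^1}^2$. Moreover
$\|\tilde\psi_0-\psi_0\|_{H^1}\leq C\|w\|^2$ and $S'(\Psi)=0$. Hence
$|S(\tilde\psi_0)-S(\psi_0)|\leq\gamma\|w\|_{H^1}^2$ for $\psi$ close
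enough to $\Psi$. As $\psi$ and $\tilde\psi_0$ have the same mass,
\eqref{local} follows.

Assume by contradiction that the theorem fails for some
$\eps\in(0,\eps_0)$. By continuity in time and the conservation laws, there
are $\psi^j\in H^1_n$ with $\dist_{H^1}(\psi^j,\cG_c)=\eps$,
$\|\psi^j\|^2\to c$ and $E(\psi^j)\to m(c)$. Multiplying by constants which
tend to $1$, we may assume that $\|\psi^j\|^2=c$, the distance now tending
to $\eps$. Since $E(\tilde\psi_0^j)\geq m(c)$, inequality~\eqref{local}
shows that $w^j\to0$ in $H^1$ and that $e^{-i\theta}\tilde\psi_0^j$ is a
minimizing sequence for~\eqref{min}. By Proposition~\ref{exist},
$\dist_{H^1}(\psi^j,\cG_c)\to0$. This contradiction completes the
proof.\qed

\begin{thebibliography}{99}

\bibitem{BaRo} M. Badiale, S. Rolando, Vortices with prescribed $L^2$ norm
in the nonlinear wave equation, {\em Adv. Nonlinear Stud.} {\bf 8} (2008),
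817--842.

\bibitem{CC} L. Caffarelli, A. C\'ordoba, Uniform convergence of a singular
perturbation problem, {\em Comm. Pure Appl. Math.} {\bf 48} (1995), 1--12.

\bibitem{Caz} T. Cazenave, {\em Semilinear Schr\"odinger equations},
Courant Lecture Notes 10, American Mathematical Society, 2003.

\bibitem{CL} T. Cazenave, P.L. Lions, Orbital stability of standing waves
for some nonlinear Schr\"odinger equations, {\em Comm. Math. Phys.}
{\bf 85} (1982), 549--561.

\bibitem{CM} S. Cuccagna, M. Maeda, On orbital instability of spectrally
stable vortices of the NLS in the plane, {\em J. Nonlinear Sci.} {\bf 26}
(2016), 1851--1894.

\bibitem{FMP} N. Fusco, F. Maggi, A. Pratelli, The sharp quantitative
isoperimetric inequality, {\em Ann. of Math.} {\bf 168} (2008), 941--980.

\bibitem{GSS} M. Grillakis, J. Shatah, W. Strauss, Stability theory of
solitary waves in the presence of symmetry, II, {\em J. Funct. Anal.}
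{\bf 94} (1990), 308--348.

\bibitem{IW} J. Iaia, H. Warchall, Nonradial solutions of a semilinear
elliptic equation in two dimensions, {\em J. Differential Equations}
{\bf 119} (1995), 533--558.

\bibitem{JS} L. Jeanjean, M. Squassina, An approach to minimization under
constraint: the added mass technique, arXiv:0906.1081.

\bibitem{Kar} Y.V. Kartashov, B.A. Malomed, L. Tarruell, L. Torner,
Three-dimensional droplets of swirling superfluids, {\em Phys. Rev. A}
{\bf 98} (2018), 013612.

\bibitem{Li} Y. Li et al., Two-dimensional vortex quantum droplets,
{\em Phys. Rev. A} {\bf 98} (2018), 063602.

\bibitem{Lio} P.L. Lions, The concentration-compactness principle in the
calculus of variations. The locally compact case, part 2, {\em Ann. Inst.
H. Poincar\'e Anal. Non Lin\'eaire} {\bf 1} (1984), 223--283.

\bibitem{Lop} O. Lopes, Radial symmetry of minimizers for some translation
and rotation invariant functionals, {\em J. Differential Equations}
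{\bf 124} (1996), 378--388.

\bibitem{Mih} D. Mihalache et al., Stable spinning optical solitons in
three dimensions, {\em Phys. Rev. Lett.} {\bf 88} (2002), 073902.

\bibitem{Mir} P. Mironescu, On the stability of radial solutions of the
Ginzburg-Landau equation, {\em J. Funct. Anal.} {\bf 130} (1995), 334--344.

\bibitem{Miz} T. Mizumachi, Instability of vortex solitons for 2D focusing
NLS, {\em Adv. Differential Equations} {\bf 12} (2007), 241--264.

\bibitem{Mod} L. Modica, The gradient theory of phase transitions and the
minimal interface criterion, {\em Arch. Rational Mech. Anal.} {\bf 98}
(1987), 123--142.

\bibitem{PW} R.L. Pego, H.A. Warchall, Spectrally stable encapsulated
vortices for nonlinear Schr\"odinger equations, {\em J. Nonlinear Sci.}
{\bf 12} (2002), 347--394.

\bibitem{QM} M. Quiroga-Teixeiro, H. Michinel, Stable azimuthal stationary
state in quintic nonlinear optical media, {\em J. Opt. Soc. Amer. B}
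{\bf 14} (1997), 2004--2009.

\bibitem{Zha} X. Zhang, On the Cauchy problem of 3-D energy-critical
Schr\"odinger equations with subcritical perturbations, {\em J.
Differential Equations} {\bf 230} (2006), 422--445.

\end{thebibliography}
\end{document}
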